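# Witten's r-spin class at r = 0 and strata of holomorphic differentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Janda, Pandharipande, Pixton and Zvonkine that the class of a stratum of holomorphic differentials is the value at $r=0$ of Witten's $r$-spin class. The proof works in the Chow ring and on the moduli space of $k$-spin curves for every $k$. It therefore also gives the refinement by spin parity conjectured by Holmes, Politopoulos and Sauvaget. We further prove that Witten's class always lies in the tautological Chow ring, answering a question of Pandharipande, Pixton and Zvonkine.

## 1. Introduction

We work over $\mathbb C$. The Chow groups $A_*$ have rational coefficients.

Let $r\ge2$, and let $a=(a_1,\dots,a_n)$ satisfy $0\le a_i\le r-2$ and $r\mid 2g-2-\sum a_i$. Let $\epsilon_r:\overline M^{r}\to\overline M_{g,n}$ be the stack of $r$-th roots of $\omega(-\sum a_ix_i)$. It carries Witten's class $c_r$, constructed as an algebraic cycle in [PV], of codimension
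$$\delta=\frac{(r-2)(g-1)+\sum a_i}{r}.$$
Witten's $r$-spin class is $W^r_{g,n}(a)=r^{1-g}\epsilon_{r*}c_r\in A^\delta(\overline M_{g,n})$.

If $\sum a_i=2g-2$, then $\delta=g-1$ for every $r$. This is also the codimension of the stratum
$$H_g(a)=\{(C,x_1,\dots,x_n)\in M_{g,n}:\ \omega_C\cong\mathcal O(\textstyle\sum a_ix_i)\}.$$

### Previous results

Pandharipande, Pixton and Zvonkine proved that $W^r_{g,n}(a)$ is tautological in cohomology [PPZ1]. For $\sum a_i=2g-2$, they proved that the cohomology class $r^{g-1}W^r_{g,n}(a)$ is a polynomial in $r$ for large $r$ [PPZ2, Theorem 7]. Both proofs use Teleman's classification, which is topological. Whether Witten's class is tautological in Chow is stated as an open question in [PPZ2, §0.3].

With Janda, they conjectured that the constant term of this polynomial is $(-1)^g[\overline H_g(a)]$ [PPZ2, Conjecture A.1]. An approach through logarithmic gauged linear sigma models was announced in [CJRS, CJR]. It relies on a localization formula which those papers defer to later work. I know of no completed proof, and the statement is still listed as a conjecture in [HPS], together with a conjectural refinement by spin parity.

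The classes $[\overline H_g(a)]$ are known to be tautological in Chow and recursively computable, by [Sa], or by [FP, HS, BHPSS]. The same holds for their even and odd parts [HPS]. These results do not involve Witten's class.

### New results

Suppose $a_i\ge0$ and $\sum a_i=2g-2$. The stack $\overline M^k$ then makes sense for every $k\ge1$. Let $H^k\subset\overline M^k$ be the locus of smooth curves whose $k$-th root is trivial. It is a $\mu_k$-gerbe over $H_g(a)$.

**Theorem A.** *Fix $k\ge1$. The push-forward of $c_{kr}$ along $\overline M^{kr}\to\overline M^k$, $L\mapsto L^{r}$, is a polynomial in $r$ for large $r$, with coefficients in $A^{g-1}(\overline M^k)$. Its constant term is $(-1)^gk\,[\overline{H^k}]$.*

For example, take $g=n=1$. Then $c_{kr}$ is $1-kr$ on the trivial root and $1$ on the others, and its push-forward is $r[\overline M^k]-k[\overline{H^k}]$.

The case $k=1$ is Conjecture A.1, strengthened from cohomology to Chow.

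**Corollary 1.** *The class $r^{g-1}W^r_{g,n}(a)\in A^{g-1}(\overline M_{g,n})$ is a polynomial in $r$ for large $r$, and*
$$r^{g-1}W^r_{g,n}(a)\big|_{r=0}=(-1)^g[\overline H_g(a)].$$

If $r$ and all $a_i$ are even, then $\theta=L^{r/2}(\sum\frac{a_i}2x_i)$ is a theta characteristic. Its parity is locally constant [Co]. Define $W^{r,\pm}_{g,n}(a)$ by weighting $c_r$ with $(-1)^{h^0(\theta)}$. Multiplying the case $k=2$ by this sign and pushing forward proves [HPS, Conjecture 1.2], in the normalization of [PPZ2].

**Corollary 2.** *For large even $r$, the class $r^{g-1}W^{r,\pm}_{g,n}(a)$ is a polynomial in $r$ with constant term $(-1)^g\big([\overline H_g(a)^{\rm even}]-[\overline H_g(a)^{\rm odd}]\big)$.*

Section 7 extends Corollary 1, in cohomology, to meromorphic differentials with vanishing residues. Our second theorem needs no condition $\sum a_i=2g-2$.

**Theorem B.** *For all $r,g,n,a$, the class $W^r_{g,n}(a)$ lies in the tautological ring $R^*(\overline M_{g,n})\subset A^*(\overline M_{g,n})$.*

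### Method

The key idea of [JPPZ] is that the Gromov–Witten theory of an $r$-th root stack over a target variety is polynomial in $r$, and that only relative geometry survives at $r=0$. Witten's class is not a Gromov–Witten class: it is defined by a cosection $s^{r-1}$ which itself depends on $r$.

We remove this difficulty by letting the line bundle $\omega$ vary in the Jacobian. The cosection can then be moved from the obstruction space of the root to the normal bundle of the zero section of the Jacobian (Proposition 3.1). Thus the push-forward of Witten's class is obtained from a Gromov–Witten class of a root stack by an operation *independent of $r$*. Applied to the relative class, the same operation gives the stratum.

## 2. Localized Euler classes

Let $E$ be a vector bundle on a Deligne–Mumford stack $X$. Let $\sigma$ be a section and $\tau:E\to\mathcal O$ a cosection with $\tau(\sigma)=0$. We write $Z(\cdots)$ for common zero schemes and $e(E,\sigma)$ for the localized top Chern class.

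The localized Gysin map of Kiem and Li [KL, §2], applied to normal cones of $Z(\sigma)$, defines
$$e(E,\sigma,\tau):A_*(X)\to A_{*-\operatorname{rk}E}(Z(\sigma,\tau)).$$
This operation depends only on $\tau|_{Z(\sigma)}$, up to a nonzero scalar. It agrees with the construction of [PV] by localized Chern characters, and is a bivariant class [KO]. So it commutes with proper push-forward, flat pull-back, Gysin maps and Chern classes.

On an integral stack, blowing up $Z(\tau)$ reduces its computation to two rules:

1. If $\tau=0$, then $e(E,\sigma,\tau)=e(E,\sigma)$.
2. If $\tau$ maps $E$ onto $\mathcal O(-\Delta)$ for an effective Cartier divisor $\Delta$, then $e(E,\sigma,\tau)=-\Delta\cdot e(\ker\tau,\sigma)$.

We need two standard consequences.

**Lemma 2.1.** *Let $E=E_1\oplus E_2$, $\sigma=(\sigma_1,\sigma_2)$ and $\tau=(\tau_1,\tau_2)$. As operations with values in $A_*(Z(\sigma_1,\sigma_2,\tau_2))$,*
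$$e(E,\sigma,\tau)=e(E_2,\sigma_2,\tau_2)\circ e(E_1,\sigma_1).$$

*Proof.* We may assume that $X$ is integral and evaluate on $[X]$. Let $\mathcal X\subset E_1\times\mathbb A^1$ be the closure of the graph of $\sigma_1/t$. The tautological section $u$ of $E_1$ satisfies $tu=\sigma_1$ on $\mathcal X$. So the cosection $(t\tau_1,\tau_2)$ kills the section $(u,\sigma_2)$. Their common zeros lie over $Z(\sigma_1,\sigma_2,\tau_2)$, and the fibres at $t=1$ and $t=0$ give the same class there.

The fibre at $t=1$ gives the left side. The fibre at $t=0$ is the normal cone in $E_1|_{Z(\sigma_1)}$, with cosection $(0,\tau_2)$. The two rules and the multiplicativity of top Chern classes give
$$e(E,(u,\sigma_2),(0,\tau_2))=e(E_2,\sigma_2,\tau_2)\circ e(E_1,u).$$
Finally, $e(E_1,u)$ takes the normal cone to $e(E_1,\sigma_1)[X]$. ∎

**Lemma 2.2.** *Suppose $X$ and $Z=Z(\sigma)$ are smooth, and let $\mathrm{Ob}=E|_Z/N_{Z/X}$ have rank $m$. Then $\tau$ induces a section $\bar\tau$ of $\mathrm{Ob}^\vee$. If $Z(\bar\tau)$ has codimension $m$ in $Z$, then*
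$$e(E,\sigma,\tau)[X]=(-1)^m[Z(\bar\tau)].$$

*Proof.* Differentiating $\tau(\sigma)=0$ shows that $\tau$ kills $N_{Z/X}$, which is the normal cone. For $m=0$ the claim is rule 1. Otherwise blow up $Z(\bar\tau)$ in $Z$. Rule 2 gives $-\Delta\cdot c_{m-1}(\ker\bar\tau)$. The divisor $\Delta$ is a $\mathbb P^{m-1}$-bundle over $Z(\bar\tau)$. On its fibres $\ker\bar\tau=\Omega^1(1)$, whose top Chern number is $(-1)^{m-1}$. ∎

## 3. Witten's class and the Jacobian

### 3.1. Sections and roots

Let $\pi:C\to T$ be a family of prestable curves, possibly twisted, and let $L$ be a line bundle on $C$. Write $R\pi_*L=[A\to B]$ with $A,B$ vector bundles. The differential gives a section $\sigma$ of $B$ on $\operatorname{Tot}A$. Its zero scheme $\Sigma(L)$ parametrizes sections of $L$ on the fibres of $\pi$. Put
$$[\Sigma(L)]^{\rm vir}=e(B,\sigma)[\operatorname{Tot}A].$$
This class is independent of the resolution. Its formation commutes with proper push-forward, flat pull-back and Gysin maps in $T$.

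Let $M$ be a line bundle of degree divisible by $r$ on an untwisted family. Let $T_r\to T$ be the stack of $r$-th roots $L$ of $M$. The curves are twisted only at nodes, where the stabilizers act faithfully on $L$. The map $T_r\to T$ is proper, flat and quasi-finite, and commutes with base change (see [AJ, Ch]).

The map $\Sigma(L)\to\Sigma(M)$, $s\mapsto s^r$, is proper. Indeed, over $T_r$ it is a homogeneous map of cones under which only zero maps to zero. We denote by
$$\Theta_r(M)\in A_*(\Sigma(M))$$
the push-forward of $[\Sigma(L)]^{\rm vir}$.

We use the description of Witten's class due to Chang, Li and Li. Take the universal root $L$ over $\overline M^r$. At a point $s\in\Sigma(L)$ there is a cosection
$$B\to H^1(L)\xrightarrow{\ s^{r-1}\ }H^1(L^r)\to H^1(\omega)=\mathbb C.\tag{1}$$
By Serre duality it vanishes only for $s=0$. The Kiem–Li Gysin map for this cosection, applied to the normal cone of $\Sigma(L)$ in $\operatorname{Tot}A$, gives $(-1)^\delta c_r$ [CLL]. The sign reflects the convention that $c_r=c_{\rm top}((R^1\pi_*L)^\vee)$ when $L$ has no sections.

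### 3.2. Moving the cosection

Assume $n\ge1$. Let $J\to\overline M_{g,n}$ parametrize line bundles $N$ of degree zero on every component, trivialized at $x_1$. It is smooth and separated of relative dimension $g$, and its coarse space is quasi-projective. Write $\omega_N=\omega\otimes N$.

A nonzero section of $N^{-1}$ has no zeros, so $H^1(\omega_N(x_1))=0$. Hence
$$F=\big(\pi_*\omega_N(x_1)\big)^\vee=R^1\pi_*N^{-1}(-x_1)$$
is a vector bundle of rank $g$ on $J$. The residue at $x_1$ is a section $\nu$ of $F$. By duality, $\nu$ is the obstruction to extending the trivialization at $x_1$ to a section of $N^{-1}$. Therefore $Z(\nu)$ is, as a scheme, the zero section $\overline M_{g,n}\subset J$. In particular, $\nu$ is a regular section.

Suppose a stack over $J$ carries a section $\varphi$ of $\omega_N$ on its curve. Then $\varphi$ is a cosection of $F$. It has no residue at $x_1$, so $\varphi(\nu)=0$. We write
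$$\Phi=e(F,\nu,\varphi).$$

Put $L_1=\omega_N(-\sum a_ix_i)$. Let $J_r\to J$ be the stack of $r$-th roots $L_r$ of $L_1$. It is smooth and connected, and $\nu$ cuts out $\overline M^r\subset J_r$. Since all $a_i\ge0$, we can take $\varphi=s^r$ on $\Sigma(L_r)$. This gives
$$\Phi:A_*(\Sigma(L_r))\to A_{*-g}(\overline M^r).$$
These operations commute with push-forward along the power maps $\Sigma(L_{kr})\to\Sigma(L_k)$.

**Proposition 3.1.** $\ \Phi[\Sigma(L_r)]^{\rm vir}=(-1)^\delta c_r$ *in* $A_*(\overline M^r)$.

*Proof.* Write $L=L_r$. By Jouanolou's trick we may pull everything back to an affine bundle over $J_r$ whose coarse space is affine. This induces isomorphisms on Chow groups. Quasi-coherent sheaves on the base now have no higher cohomology, and surjections of vector bundles split.

The bundle $\omega_{\log}^{2}$ is relatively ample, and is trivial along the markings and nodes. A high power of it therefore has a section equal to $1$ there. Its zero scheme $Q$ is a relative effective divisor disjoint from the markings and nodes. We may assume $R^1\pi_*L(Q)=0$. Take
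$$A=\pi_*L(Q),\qquad B=\pi_*\big(L(Q)|_Q\big).$$
Then $\sigma(y)$ is the polar part of $y\in A$. We construct a cosection of $B\oplus F$ on all of $\operatorname{Tot}A$ which kills $(\sigma,\nu)$.

Choose a splitting $\iota'$ of the surjection in
$$0\to F^\vee\to\pi_*\omega_N(x_1+rQ)\to\pi_*\big(\omega_N(rQ)|_{rQ}\big)\to0,$$
and put $\ell=\operatorname{res}_{x_1}\circ\,\iota'$. For $y\in A$, let $\bar y$ be its restriction to $rQ$. Define
$$\varphi=y^r-\iota'(\bar y^r)\in F^\vee.$$
Since $y^r$ has no pole at $x_1$, we have $\varphi(\nu)=-\ell(\bar y^r)$.

Next choose a splitting $\iota$ of $\pi_*(L(Q)|_{rQ})\to B$, and put $z=\bar y-\iota\sigma(y)$. The section $z$ vanishes on $Q$, so $z^r=0$ on $rQ$. Define a cosection of $B$ by
$$\tau(w)=\ell\Big(\iota(w)\sum_{i=0}^{r-1}\bar y^{\,i}z^{r-1-i}\Big).$$
Then $\tau(\sigma)=\ell(\bar y^r-z^r)=\ell(\bar y^r)$. Thus $\tau(\sigma)+\varphi(\nu)=0$.

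On $Z(\sigma)=\Sigma(L)$ we have $\bar y=z$ and $\varphi=y^r$. On $Z(\sigma,\nu)$ the bundle $N$ is trivial, and the residue theorem gives $\ell=-\operatorname{Res}_Q$. So there
$$\tau(w)=-r\operatorname{Res}_Q(y^{r-1}w),$$
which is a nonzero constant multiple of (1). Both $Z(\sigma,\nu,\varphi)$ and $Z(\sigma,\nu,\tau)$ therefore have support $\overline M^r$.

Apply Lemma 2.1 to $e(B\oplus F,(\sigma,\nu),(\tau,\varphi))[\operatorname{Tot}A]$ in both orders. Cutting first by $\sigma$ gives $\Phi[\Sigma(L)]^{\rm vir}$. Cutting first by the regular section $\nu$ gives $e(B,\sigma,\tau)[\operatorname{Tot}A|_{\overline M^r}]=(-1)^\delta c_r$. ∎

## 4. Root stacks and relative maps

Let $S$ be a line bundle on a smooth projective variety $Y$. Let $P=\mathbb P(\mathcal O\oplus S)$ be its projective completion, with zero section $D_0$ and infinity section $D_\infty$. Let $P[r]$ be the $r$-th root stack of $P$ along $D_0$.

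### 4.1. The constant term in r

The following consequence of [JPPZ] is due to Tseng and You [TY]. For the cycle form, see [FWY, Theorem 3.1 and the discussion following it].

**Theorem 4.1.** *Let $D$ be a smooth divisor in a smooth projective variety $X$. Fix $g,n,\beta$ and positive integers $\kappa_1,\dots,\kappa_m$ with sum $\beta\cdot D$, where $m\ge0$. Consider twisted stable maps to the $r$-th root stack of $X$ along $D$, with $n$ untwisted markings and $m$ markings of ages $\kappa_i/r$.*

*The push-forward of their virtual class to $A_*(\overline M_{g,n+m}(X,\beta))$ is a polynomial in $r$ for large $r$. Its constant term is the push-forward of the virtual class of relative maps to $X/D$ with contact orders $\kappa_i$.*

*The same holds, pushing forward to maps to the coarse space, if $X$ is itself a root stack along a smooth divisor disjoint from $D$.*

We recall the proof, which also covers the last sentence.

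*Proof.* Degenerate to the normal cone of $D$. The special fibre is $X\cup P[r]$, with $(Y,S)=(D,N_{D/X})$, glued along $D_\infty$. The degeneration formula [Li, AF] gives a sum over bipartite graphs with edge weights $\kappa_e$.

The images in $X$ of the vertex classes are effective summands of $\beta$. So the graphs range over a finite set independent of $r$. A vertex $v$ on $P[r]$, with class $\beta_v$ on $D$, satisfies
$$\sum_{i\text{ at }v}\kappa_i-\sum_{e\text{ at }v}\kappa_e\equiv\int_{\beta_v}c_1(S)\pmod r.$$
For large $r$ this is an equality, and we are in the setting of [JPPZ, §3].

Suppose $v$ is stable as a map to $D$. The push-forward of its equivariant virtual class to the space of maps to $D$ is computed by localization in [JPPZ, §3.5.2]. Put $u=rt$, where $t$ is the equivariant parameter. Each term is a Laurent polynomial in $u$ with coefficients polynomial in $r$, because the classes
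$$r^{2d-2g'+1}\epsilon_*c_d(-R\pi_*L)$$
are polynomial in $r$ in every genus $g'$. Each term has a factor $r/u$ for every stable vertex over $D_0$, and one more if the target expands. Since $v$ is stable, at least one such factor occurs. So the nonequivariant class, which is the coefficient of $u^0$, is a polynomial divisible by $r$.

If $v$ is unstable, it is a totally ramified cover of a fibre, with one edge and one orbifold marking. It contributes $1/\kappa_e$, which cancels the gluing multiplicity. At $r=0$ only the graph whose vertices on $P[r]$ are all unstable survives, and it gives the relative class. ∎

### 4.2. Transfer to an arbitrary family

As in [BHPSS], we use projective spaces as targets to reach arbitrary line bundles.

Let $T$ be a smooth, connected, separated Deligne–Mumford stack with quasi-projective coarse space. Let $C\to T$ be a projective family of $n$-pointed prestable curves, with a line bundle $M$. There is a finite flat surjection $b:T^\sharp\to T$ from a smooth quasi-projective scheme [KV, Kr].

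On the curve over $T^\sharp$, choose a relatively ample line bundle $G$ such that $G$ and $G\otimes M$ are globally generated and have no $H^1$ on fibres. They define a map $f$ to $Y=\mathbb P^l\times\mathbb P^l$ with $f^*S=M$, where $S=\mathcal O(1,-1)$.

Let $U\subset\overline M_{g,n}(Y,\beta)$ be the open substack where $f^*\mathcal O(1,0)$ and $f^*\mathcal O(0,1)$ have no $H^1$. We use the same letter for other discrete data. The stack $U$ is open in a vector bundle over an open substack of the stack of curves with two line bundles. So $U$ is smooth, and $f^*S$ defines a smooth map from $U$ to the universal Picard stack.

The map $f$ gives a morphism $h:T^\sharp\to U$ of smooth stacks. Define
$$\lambda=\frac1{\deg b}\,b_*h^!:\ A_*(\Sigma(f^*S))\to A_*(\Sigma(M)).$$
This operation does not depend on $r$. By the compatibilities in §3.1,
$$\lambda\,\Theta_r(f^*S)=\Theta_r(M).\tag{2}$$

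The stack $\Sigma(f^*S)$ is the open substack of stable maps to $P$ which avoid $D_\infty$ and project into $U$. Its preimage in the stack of maps to $P[r]$ parametrizes an $r$-th root $L$ of $f^*S$ together with a section of $L$. The obstruction theory relative to the smooth stack $U_r$ is $R\pi_*L$.

Consequently, $\Theta_r(f^*S)$ is the restriction to $\Sigma(f^*S)$ of the push-forward of the virtual class of maps to $P[r]$ with untwisted markings.

### 4.3. The relative class

For a nodal curve $C$, let $\mathrm{CH}_0(C)$ be its integral Chow group of zero-cycles. It is the Picard group of the normalization, modulo the differences of the two preimages of each node.

Consider relative stable maps to $P/D_0$ which avoid $D_\infty$, project into $U$, and have contact orders $\kappa_i$ at markings $p_i$. Their moduli space maps properly to $\Sigma(f^*S(-\sum p_i))$. Let $\mathsf R$ be the push-forward of its virtual class, regarded as a class on the image. The logarithmic tangent bundle of the fibres is $\mathcal O(D_\infty)$, which is trivial on these maps. So $\mathsf R$ has dimension $\dim U-g+1$.

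Over smooth curves, the condition $f^*S\cong\mathcal O(\sum\kappa_ip_i)$ defines a smooth substack of $U$ of codimension $g$. Let $\Lambda$ be the line bundle over it with fibre $H^0(f^*S(-\sum\kappa_ip_i))$.

**Lemma 4.2.**

(a) *At every point of the image, $c_1(f^*S)=\sum\kappa_ip_i$ in $\mathrm{CH}_0(C)$.*

(b) *Over smooth curves, the image is $\Lambda$ and $\mathsf R=[\Lambda]$.*

*Proof.* (a) A relative map gives a nonzero rational section of $f^*S$ on each component of its domain. The orders at the two branches of a node are opposite. The only other zeros or poles are the zeros of order $\kappa_i$ at $p_i$. This proves the relation on the domain, and we push it forward to the stabilization $C$.

(b) Let $C$ be smooth. If the section is zero, the point lies in $\Lambda$ by (a).

Suppose the section is nonzero. The rest of the domain then consists of rational trees in fibres, each attached to $C$ once and carrying at most one marking. Such a tree can only be a chain of covers totally ramified at both ends. Stability excludes a level made only of such covers, so the target does not expand.

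Hence, where the section is nonzero, the moduli space is the complement of the zero section in $\Lambda$. This is smooth of the virtual dimension. The zero section has smaller dimension, so $\mathsf R=[\Lambda]$. ∎

For any integer vector $\mu$ with sum $2g-2$, give $H_g(\mu)$ the scheme structure of the preimage of the zero section of the Jacobian. It is smooth. Its codimension is $g-1$ if all $\mu_i\ge0$, and $g$ otherwise [Po, FP, Sch]. The following count is due to Farkas and Pandharipande [FP].

**Lemma 4.3.** *Let all $\mu_i\ge0$. The singular stable curves with $c_1(\omega_C)=\sum\mu_ix_i$ in $\mathrm{CH}_0(C)$ lie in a countable union of locally closed substacks of codimension at least $g$ in $\overline M_{g,n}$.*

*Proof.* The relation gives a meromorphic differential on each component of the normalization. It has order $\mu_i$ at $x_i$, its orders at the two branches of a node sum to $-2$, and it has no other zeros or poles.

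Fix the dual graph $(V,E)$ and these orders. Since there is a node, some component has a pole. So at most $|V|-1$ components carry holomorphic differentials. The codimension is therefore at least $|E|+\sum g_v-(|V|-1)=g$. ∎

## 5. Proof of Theorem A

Here $\sum a_i=2g-2$, so $n\ge1$ and $L_1$ has degree zero.

The root $L_k$ lives on a twisted curve. To apply §4 we replace it by a line bundle on an ordinary curve, as in [Co, Ch]. For $k=1$ this step and Lemma 5.1 are vacuous.

The direct image $\mathcal F_k$ of $L_k$ on the coarse curve $C\to J_k$ is a flat family of torsion-free sheaves of rank one. Put
$$\widetilde C=\operatorname{Proj}\operatorname{Sym}\mathcal F_k,\qquad\widetilde L=\mathcal O(1).$$
Then $\widetilde C$ is a family of prestable curves, with an exceptional line over each node where $\mathcal F_k$ is not free. The bundle $\widetilde L$ has degree one on these lines. Its derived direct image on $C$ is $\mathcal F_k$, compatibly with base change [EP]. In particular $\Sigma(\widetilde L)=\Sigma(L_k)$.

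**Lemma 5.1.** *The push-forward of $[\Sigma(L_{kr})]^{\rm vir}$ to $\Sigma(L_k)$ is $\Theta_r(\widetilde L)$.*

*Proof.* Let $J'\to J_k$ be the stack of $r$-th roots $L'$ of $\widetilde L$. Let $\mathcal F'$ be the direct image of $L'$ on $C$.

On a twisted exceptional line, $L'$ has degree $1/r$, and its two ages are less than $1$. Its direct image on the coarse line therefore has degree at least $-1$, so it has no $H^1$. It also has no nonzero section vanishing at both nodes, since the $r$-th power would be such a section of $\mathcal O(1)$. By cohomology and base change, $\mathcal F'$ is the derived direct image of $L'$, and it is flat over $J'$ with torsion-free fibres.

The stacks $J'$ and $J_{kr}$ agree over smooth curves, and this locus is dense in both. Choose a smooth stack $Z$ which is proper and birational over both. On $C_Z$ the sheaves $\mathcal F'$ and $\mathcal F_{kr}$ are Cohen–Macaulay.

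Away from the nodes, these sheaves are $r$-th roots of the same line bundle on a smooth stack. They are isomorphic as roots on a dense open subset. Isomorphisms of roots form a finite étale cover, so the isomorphism extends to the whole complement of the nodes. The nodes have codimension two in $C_Z$, so it extends across them as well. It respects the $r$-th power maps to $\mathcal F_k$, because it does so generically.

Both classes are therefore the push-forward of the virtual class of the same scheme of sections over $Z$. ∎

**Polynomiality.** Apply §4.2 to $(J_k,\widetilde C,\widetilde L)$. By Proposition 3.1, Lemma 5.1 and (2), the push-forward of $(-1)^{g-1}c_{kr}$ to $\overline M^k$ is
$$\Phi\,\lambda\,\Theta_r(f^*S).$$
Neither $\Phi$ nor $\lambda$ depends on $r$. Apply Theorem 4.1 to $(P,D_0)$ with $m=0$, and restrict to $\Sigma(f^*S)$. It shows that this class is a polynomial in $r$ for large $r$, with constant term $\Phi\lambda\mathsf R$. It remains to prove
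$$\Phi\lambda\mathsf R=-k\,[\overline{H^k}].\tag{3}$$

**The boundary does not contribute.** Both operations respect supports. By Lemma 4.2(a), $\Phi\lambda\mathsf R$ is defined on a closed subset $Z_0\subset\overline M^k$ on which $c_1(\widetilde L)=0$ in $\mathrm{CH}_0(\widetilde C)$. The class has codimension $g-1$ in $\overline M^k$.

The push-forward of $k\,c_1(\widetilde L)$ to $\mathrm{CH}_0(C)$ is $c_1(L_1)$. Indeed, on the non-exceptional components, the map $\widetilde L^k\to L_1$ vanishes only at the two points over each exceptional node, with orders adding to $k$. The degree $k$ on the exceptional line compensates for this.

So $c_1(\omega_C)=\sum a_ix_i$ on $Z_0$. By Lemma 4.3, the boundary part of $Z_0$ has codimension at least $g$ in $\overline M^k$. By excision, it suffices to compute our class on the part of $Z_0$ over smooth curves.

**Smooth curves.** Let $J^0\subset J_k$ be the locus of smooth curves on which $L_k$ is trivial. It is a $\mu_k$-gerbe over the section $N=\omega^{-1}(\sum a_ix_i)$ of $J$ over $M_{g,n}$. Let $\Lambda^0\to J^0$ be the line bundle of sections of $L_k$.

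The scheme $h^{-1}\Lambda=b^{-1}\Lambda^0$ has the expected dimension, $\Lambda$ is smooth, and $b$ is flat. So Lemma 4.2(b) gives $\lambda\mathsf R=[\Lambda^0]$ over smooth curves.

The zero scheme of $\nu$ on $J^0$ is $H^k$, which is smooth of codimension $g-1$. Its zero scheme on $\Lambda^0$ is therefore the smooth stack $\Lambda^0|_{H^k}$, and $\mathrm{Ob}$ has rank one. The cosection $s^k$ vanishes to order exactly $k$ along the zero section of $\Lambda^0|_{H^k}$, and nowhere else. Lemma 2.2 gives $\Phi[\Lambda^0]=-k[H^k]$.

This proves (3) and Theorem A. ∎

## 6. Proof of Theorem B

Fix $r$ and $a$. We may assume $n\ge1$. Indeed, $W^r_{g,1}(0)$ is the pull-back of $W^r_{g,0}$, so $\psi_1W^r_{g,1}(0)$ pushes forward to $(2g-2)W^r_{g,0}$.

Apply §4.2 to $(J,C,L_1)$. Take $G$ to be a power of $\omega_{\log}$ twisted by a line bundle from $J^\sharp$. The degree of $f$ on a subcurve is then determined by the dual graph. Proposition 3.1 and (2) give
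$$(-1)^\delta r^{g-1}W^r_{g,n}(a)=\Phi\,\lambda\,\Theta_r(f^*S).\tag{4}$$
We now keep all the terms of the degeneration formula.

**Step 1: degeneration.** Degenerate $P[r]$ to $P\cup P[r]$, as in the proof of Theorem 4.1. This writes $\Theta_r(f^*S)$ as a finite rational combination of terms indexed by connected bipartite graphs.

*Upper* vertices carry maps to $P/D_0$ avoiding $D_\infty$. *Lower* vertices carry maps to $P[r]/D_\infty$ with no orbifold markings. Each edge has a contact order $\kappa_e>0$. A term is the product of the vertex virtual classes, cut by the diagonals of $Y$ at the edges, and pushed forward to $\Sigma(f^*S)$. The section is given by the upper vertices and extended by zero.

Every upper vertex has nonzero class in $Y$. It is either the only vertex, or $S$ has degree $\sum\kappa_e>0$ on it.

Suppose a lower vertex $v$ is unstable as a map to $Y$. It then has genus zero, class zero and valence $n_v\le2$. Its moduli space is empty unless $\sum\kappa_e=rj_v$ for an integer $j_v\ge1$. In that case its virtual dimension is $\dim Y+j_v+n_v-2$. The term depends only on the push-forward of this virtual class to $Y$. That push-forward vanishes unless $j_v=n_v=1$, when it is a multiple of $[Y]$.

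We replace each such vertex and its edge by an *extra leg* of contact order $r$ on the adjacent upper vertex. Extra legs are forgotten in the push-forward. Let $\Gamma$ be one of the resulting graphs. Each vertex $v$ now has a space $U_v$ of stable maps to $Y$. An upper vertex carries the class $\mathsf R_v$ of §4.3. A lower vertex carries a class $\mathsf T_v\in A^*(U_v)$, the push-forward of the virtual class of maps to $P[r]/D_\infty$.

**Step 2: the lower classes are tautological.** The decorated strata classes of [JPPZ, §0.4] are boundary strata decorated by $\psi$ classes, evaluations of $c_1(S)$, and the classes $\pi_*(c_1(\omega_{\log})^ic_1(f^*S)^j)$. Call a class on $U_v$ *tautological* if it is a linear combination of their push-forwards along maps forgetting markings.

Let $P[r,r']$ be the root stack of $P[r]$ of order $r'$ along $D_\infty$. By Theorem 4.1, $\mathsf T_v$ is the constant term in $r'$ of the push-forwards of virtual classes of maps to $P[r,r']$. It is thus a linear combination of finitely many such push-forwards.

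Compute each of them by localization for the fibrewise torus action [Liu]. The edges of a fixed locus are covers of fibres. Its stable vertices are stacks of roots $L$ of line bundles $f^*S^{\pm1}(-\sum w_ix_i)$. The inverse Euler class of the virtual normal bundle is a series in $\psi$ classes, evaluations of $c_1(S)$, and Chern classes of $-R\pi_*L$.

These Chern classes push forward to decorated strata classes, by the Grothendieck–Riemann–Roch calculation of [JPPZ, §2]. That calculation is valid for every order of root and every degree divisible by it. Contracting the edges amounts to gluing and then forgetting markings. Hence $\mathsf T_v$ is tautological.

**Step 3: transfer.** Let $U_\Gamma\to U$ be the stack of maps glued along $\Gamma$. Let $\mathsf R_\Gamma$ be obtained from
$$\prod_{v\text{ upper}}\mathsf R_v\times\prod_{v\text{ lower}}[U_v]$$
by the Gysin map of the diagonals. The term of $\Gamma$ is a multiple of the push-forward of $\prod\mathsf T_v\cap\mathsf R_\Gamma$.

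The fibre product $U_\Gamma\times_UJ^\sharp$ is empty unless $\Gamma$ without its extra legs is a stable graph, with the vertex degrees prescribed by that graph. In that case it equals $J_\Gamma\times_JJ^\sharp$, where
$$\overline M_\Gamma=\prod_v\overline M_{g_v,n_v},\qquad J_\Gamma=\overline M_\Gamma\times_{\overline M_{g,n}}J.$$
So $\lambda\mathsf R_\Gamma$ is defined over $J_\Gamma$, and $\Phi\lambda\mathsf R_\Gamma$ is defined on $\overline M_\Gamma$.

The pull-backs of the $\mathsf T_v$ depend only on the curves and on $L_1$. They therefore descend to operational classes on $J_\Gamma$, which commute with $\Phi$. On the zero section, $L_1$ is the pull-back of $\omega(-\sum a_ix_i)$. So they restrict to ordinary tautological classes on $\overline M_\Gamma$.

It remains to show that $\Phi\lambda\mathsf R_\Gamma$ is tautological.

**Step 4: the upper classes give strata.** Let $m$ be the number of upper vertices. For an upper vertex $v$, let $\mu_v$ have entry $a_i$ at each original leg, $\kappa_e-1$ at each edge, and $r$ at each extra leg. All entries are nonnegative. Put
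$$H_\Gamma=\prod_{v\text{ upper}}H_{g_v}(\mu_v)\times\prod_{v\text{ lower}}M_{g_v,n_v}.$$
We claim that
$$\Phi\lambda\mathsf R_\Gamma=(-1)^m[\overline H_\Gamma].\tag{5}$$
Both sides have codimension $\sum_{v\text{ upper}}(g_v-1)$ in $\overline M_\Gamma$.

Suppose $N$ is trivial. On an upper curve $C_v$, the bundle $L_1$ is the pull-back of $\omega(\sum p_e-\sum a_ix_i)$ from the curve obtained by forgetting the extra legs and stabilizing. Here the $p_e$ are the points at the edges. Contracting a rational tail or bridge induces an isomorphism on $\mathrm{CH}_0$ which preserves the canonical class.

So Lemma 4.2(a) shows that, on the support of the left side, each upper $C_v$ satisfies the relation of Lemma 4.3 for $\mu_v$. The boundary part of the support thus has larger codimension than the class. As in §5, it suffices to work where all the $C_v$ are smooth.

There, restricting the line bundle to the upper components defines smooth maps from $U_\Gamma$ and from $J_\Gamma$ to the product of their universal Picard varieties. Let $J^0\subset J_\Gamma$ be the locus where $L_1|_{C_v}$ is the bundle of the contact divisor for every upper $v$. It is smooth of codimension $\sum_{v\text{ upper}}g_v$. By Lemma 4.2(b), $\lambda\mathsf R_\Gamma$ is the fundamental class of the rank $m$ bundle $\Lambda^0=\bigoplus\Lambda_v$ over $J^0$.

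The zero scheme of $\nu$ on $J^0$ is $H_\Gamma$. It is smooth, and its codimension in $J^0$ is $g-m$. So $\mathrm{Ob}$ has rank $m$. Over $H_\Gamma$ the cosection is a linear map $\Lambda^0\to\mathrm{Ob}^\vee$. It is injective on fibres, because it sends a tuple of sections to their extension by zero. It is therefore an isomorphism, and Lemma 2.2 gives (5).

The classes $[\overline H_{g_v}(\mu_v)]$ are tautological in Chow, as recalled in §1. Thus (4) is a linear combination of push-forwards of tautological classes along gluing and forgetful maps. This proves Theorem B. ∎

## 7. Meromorphic differentials

Let $\mu\in(\mathbb Z\setminus\{-1\})^n$ have sum $2g-2$ and exactly $m$ negative entries. Let $H^{\rm res}_g(\mu)\subset H_g(\mu)$ be the locus where all residues vanish. Write $\bar\mu$ for the vector obtained by adding $r$ to each negative entry.

**Corollary 3.** *For large $r$, the cohomology class $r^{g-1+m}W^r_{g,n}(\bar\mu)$ is a rational function of $r$. It is regular at $r=0$, with value $(-1)^g[\overline H^{\rm res}_g(\mu)]$.*

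*Proof.* For each negative $\mu_i$, choose $g_i$ with $2g_i+\mu_i\ge0$, and put $\alpha_i=(-2-\mu_i,\ 2g_i+\mu_i)$. Attach to $x_i$ a two-pointed curve of genus $g_i$, along its first marking. Let $\xi$ be the gluing map. The glued curve has genus $g'=g+\sum g_i$. Its markings carry a nonnegative vector $a'$ with sum $2g'-2$.

In the splitting axiom for Witten's class, the divisibility condition leaves a single term:
$$\xi^*\big(r^{g'-1}W^r_{g',n}(a')\big)=r^{g-1+m}W^r_{g,n}(\bar\mu)\otimes\bigotimes_i r^{g_i-1}W^r_{g_i,2}(\alpha_i).$$
The classes $[\overline H^{\rm res}]$ satisfy the splitting axiom at separating nodes, with orders adding to $-2$ [BRZ, §1.3]. Hence
$$\xi^*[\overline H_{g'}(a')]=[\overline H^{\rm res}_g(\mu)]\otimes\bigotimes_i[\overline H_{g_i}(\alpha_i)].$$

Integrate both identities over the attached factors against complementary powers of ample classes. By Corollary 1, the $i$-th factor of the first identity becomes a polynomial in $r$. Its constant term is $(-1)^{g_i}$ times the degree of $\overline H_{g_i}(\alpha_i)$. This is nonzero, since holomorphic strata are nonempty. Divide by these polynomials and apply Corollary 1 to the left side. ∎
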